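\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Tb}{\mathbb T}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Pc}{\mathcal P}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\artanh}{\operatorname{artanh}}
\renewcommand{\Re}{\operatorname{Re}}
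\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\eps}{\varepsilon}

\title{The sup-norm problem for $\GL(2)$ through squares of microlocalised vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1995 Iwaniec and Sarnak proved that a Hecke--Maa\ss{} form of eigenvalue $\lambda$ on an arithmetic hyperbolic surface has sup-norm $O(\lambda^{5/24+\eps})$. We improve this unconditionally to $O(\lambda^{1/5+\eps})$, on the compact surfaces attached to maximal orders and on compact subsets of the modular surface. The proof uses no amplifier. We realise the square of a microlocalised vector as a theta lift whose kernel splits into a unary and a ternary factor. This reduces the problem to an exponential sum over a four-dimensional lattice in which no Hecke eigenvalues appear.
\end{abstract}

\tableofcontents

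\section{Introduction}

How large can an eigenfunction of the Laplacian be on a hyperbolic surface? For arithmetic surfaces, the standard way to obtain a power saving over the local bound is to insert an amplifier into the pretrace formula. This method has spread to number fields and to groups of higher rank. In its original setting, however, it still gives the exponent that it gave thirty years ago.

Recently, Assing and Toma \cite{AT} recast the method in the language of the quantitative orbit method of Nelson and Venkatesh \cite{NV}. They replace the spherical vector by a microlocalised one and recover point values as periods over the rotation group. In the spectral aspect they arrive at the classical exponent again.

In this paper we start from the same kind of period, but then \emph{square} the microlocalised vector instead of amplifying it. The square is again microlocalised, and it has a particularly simple description as a theta lift. This leads to a better exponent.

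Section~\ref{sec:sketch} is an informal account of the argument. The local and global tools are set up in Sections~\ref{sec:local} and~\ref{sec:global}. In Section~\ref{sec:periodI} we reduce the problem to a lattice sum, which is estimated in Section~\ref{sec:lattice}. The pieces are assembled in Section~\ref{sec:periodII}.

\subsection{The main theorem}

Let $B\subset\Mat_2(\R)$ be an indefinite quaternion algebra over $\Q$ and let $\Oc\subset B$ be a maximal order. Its group $\Gamma\subset\SL_2(\R)$ of elements of norm one acts on the upper half plane $\Hb$. The surface $\Gamma\backslash\Hb$ is compact, unless $B$ is split, in which case it is the modular surface.

\begin{theorem}\label{th:main}
Let $\varphi$ be a cuspidal Hecke--Maa\ss{} form on $\Gamma\backslash\Hb$ with Laplace eigenvalue $\lambda\geq1$. For every compact set $\Omega\subseteq\Gamma\backslash\Hb$ we have
\[
\Vert\varphi|_\Omega\Vert_\infty\ll_{\Gamma,\Omega,\eps}\lambda^{\frac15+\eps}\cdot\Vert\varphi\Vert_2 .
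\]
In particular, $\Vert\varphi\Vert_\infty\ll_{\Gamma,\eps}\lambda^{\frac15+\eps}\Vert\varphi\Vert_2$ if $B$ is a division algebra.
\end{theorem}

The expected exponent is $0$, and we remain far from it. We also do not treat uniformity in the cusp or in the level.

\subsection{A short history of the spectral aspect}

Consider bounds of the form $\Vert\varphi|_\Omega\Vert_\infty\ll\lambda^{\alpha+\eps}\Vert\varphi\Vert_2$. The local bound is $\alpha=\frac14$, and Iwaniec and Sarnak \cite{IS} proved that $\alpha=\frac5{24}$ is admissible. Their exponent reappears in the hybrid bounds of Templier \cite{Te}, over totally real fields \cite{BHMM}, and in the depth aspect \cite{HS,AT}. It is still the input in recent work on $L^p$-norms \cite{Ki,HH}, and we know of no improvement in the literature.

A good lower bound for short sums of squares of Hecke eigenvalues would give $\alpha=\frac3{16}$, see \cite[Remark~1.6]{IS}. No such bound is known for cusp forms. For Eisenstein series, Young \cite{Yo} obtained $\frac3{16}$ in this way, and Blomer \cite{Bl} reached $\frac16$ by treating them as Epstein zeta functions.

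Theta lifts were used to bound fourth moments of point values by Khayutin and Steiner \cite{KS} in the weight aspect, and by Khayutin, Nelson and Steiner \cite{KNS} in the level aspect. In the spectral aspect, the fourth moment over a dyadic window is studied in \cite{St,AH}. Even a sharp estimate for it returns only the local bound.

Several of our ingredients come from the theory of triple products. The basic identity is due to Shimizu \cite{Sh}, see also \cite{Wa}. That the square of an eigenform is the Shimura lift of its product with a theta function goes back to Selberg \cite{Ci}, and Bir\'o \cite{Bi} gave a version for Maa\ss{} forms. Splitting the quaternary theta kernel into unary and ternary factors is a central device in the work of Nelson \cite{Ne1,Ne2}. Our Lemma~\ref{lm:norm} is a geometric form of the Rallis inner product formula \cite{Ra}. Finally, the sketch below is close in spirit to the treatment of $L^4$-norms of holomorphic forms in \cite{BKY}.

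\section{Sketch of the proof}\label{sec:sketch}

This section is informal and is not used later. Write $G=\SL_2(\R)$, $K=\operatorname{SO}(2)$ and $\lambda=\frac14+T^2$. We ignore powers $T^\eps$, so that the goal is $\varphi(g)\ll T^{2/5}$.

\subsection{Periods of localised vectors}

The coadjoint orbit attached to $\varphi$ is a one-sheeted hyperboloid, and $\varphi$ corresponds to the circle around its waist. For $1\leq R\leq T^{1/2}$, let $\varphi^\flat$ be a unit vector corresponding to an arc of angle $1/R$ on this circle. Then
\[
|\varphi(g)|^2\ll R\int_K|\varphi^\flat(gk)|^2\,dk=R\int_K\chi(k)\,\varphi^\flat(gk)^2\,dk
\]
for some unknown function $\chi$ of modulus one.

\subsection{Squares}

Both $|\varphi^\flat|^2$ and $(\varphi^\flat)^2$ are theta lifts of a vector $\psi$ in the Jacquet--Langlands transfer of $\varphi$. For the square, the matrices in the theta kernel are close to half-turns. Their trace is so small that it does not interact with the oscillation of the kernel. The kernel is therefore a product of a unary and a ternary theta function.

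Multiplication by the unary factor does not increase the $L^2$-norm of $\psi$. After Cauchy--Schwarz only the norm of the ternary factor is left, and we find
\[
|\varphi(g)|^4\ll\frac{T^2}{R}\cdot\mathcal K,\qquad
\mathcal K=R\int_K\int_K\chi(k)\overline{\chi(k')}\sum_\gamma\frac{m(k^{-1}\gamma k')}{\det\gamma}\,dk\,dk'.
\]
Here $\gamma$ runs over a lattice in $\Mat_2(\R)$. The function $m$ is a bounded, oscillating matrix coefficient, supported projectively in a box with sides $R^2/T$, $1/R$ and $R/T$.

\subsection{The lattice sum}

By Poisson summation we may assume that $\gamma$ has entries of size at most $T^{1/2}$. The box then contains about $R^2$ lattice points, and the trivial estimate is $\mathcal K\ll1+R^3/T$. Taking $R=T^{1/3}$ already recovers the bound $T^{5/12}$ of Iwaniec and Sarnak.

In contrast to the geometric side of an amplified pretrace formula, this sum carries no arithmetic weights. We can thus apply van der Corput's method. The averages over $k$ and $k'$ supply two further variables for stationary phase. At $R=T^{2/5}$ we save a factor $R^{1/2}$, which gives $\mathcal K\ll1$ and the theorem.

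\begin{rem}
Spectrally, $\mathcal K$ is a weighted average of central values $L(\frac12,\sigma)$ over $\sigma$ with spectral parameter $2T+O(T/R^2)$. This suggests that the limit of the method is $R=T^{1/2}$, which corresponds to $\alpha=\frac3{16}$.
\end{rem}

\section{Archimedean microlocalisation}\label{sec:local}

\subsection{Conventions}

We may assume that $T$ is large. Throughout, $e(x)=e^{2\pi ix}$ and
\[
\delta=T^{-1/5}.
\]
We fix a small $\eps>0$. We write $A\pl A'$, or $A=O^*(A')$, if $|A|\ll T^{O(\eps)}A'$. A quantity is \emph{negligible} if it is $O_N(T^{-N})$ for all $N$. For functions, this is required of all Schwartz seminorms. Implied constants may depend on $\Gamma$, $\Omega$ and $\eps$, except that those in $O(\eps)$ are absolute.

A smooth function $W$ on $\R^n$ is \emph{tame} if it is supported in $|x|\pl1$ and satisfies $\partial^jW\ll_jT^{O(\eps)(1+|j|)}$ for all multi-indices $j$. A partial Fourier transform of a tame function is tame, up to a negligible function. The letter $W$ denotes a tame function, which may change from line to line.

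\begin{lemma}\label{lm:ibp}
Let $1\leq N_1,\dots,N_n\leq T^{O(1)}$. Let $A$ be smooth and supported in a bounded set, and let $\phi$ be real and smooth on its support. Suppose that all $\partial^jA$, and all $\partial^j\phi$ with $|j|\geq2$, are $\ll_jT^{O(\eps)(1+|j|)}N_1^{j_1}\cdots N_n^{j_n}$. Then, up to a negligible error,
\[
\int A\,e(\phi)\pl\vol\{x\in\operatorname{supp}A\colon\partial_i\phi(x)\pl N_i\text{ for all }i\}.
\]
\end{lemma}
\begin{proof}
Rescale so that all $N_i=1$. Insert a smooth cutoff to $|\nabla\phi|\leq T^{C\eps}$ with $C$ large. Estimate this part trivially, and integrate by parts repeatedly in the rest.
\end{proof}

The error also decays rapidly with $\inf|\nabla\phi|$, so it can be summed over dual lattices.

\subsection{Coordinates}

We identify $\Mat_2(\R)$ with $\C^2$ by writing
\begin{equation}\label{eq:coords}
\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}u_1+v_1&v_2+u_2\\v_2-u_2&u_1-v_1\end{pmatrix},\qquad u=u_1+iu_2,\quad v=v_1+iv_2 .
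\end{equation}
Put $k_\theta=\begin{psmallmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{psmallmatrix}$, $w=k_{\pi/2}$, $n(x)=\begin{psmallmatrix}1&x\\0&1\end{psmallmatrix}$ and $a(y)=\operatorname{diag}(y^{1/2},y^{-1/2})$. The map $\gamma\mapsto k_\theta^{-1}\gamma k_{\theta'}$ is given by
\begin{equation}\label{eq:rot}
(u,v)\mapsto(e^{i(\theta'-\theta)}u,\ e^{i(\theta'+\theta)}v).
\end{equation}
We write $dz$ for the hyperbolic measure, and we give $K$ volume one.

\subsection{Wave packets and their matrix coefficients}

\begin{defn}
A \emph{wave packet} of frequency $t\asymp T$ is a function on $\Hb$ of the form
\[
F(z)=|z|^{it}\,W\Big(\frac{\log|z|}{\delta},\frac{\Re z}{\delta^3}\Big).
\]
\end{defn}

\begin{lemma}\label{lm:coeff}
Let $F_1,F_2$ be wave packets of frequency $t$. For $\det\gamma>0$ we have
\[
\int_\Hb F_1(\gamma z)\overline{F_2(z)}\,dz=\delta^4\Big|\frac ad\Big|^{it}W\Big(\frac{v_1}{\delta u_1},\frac{u_2}{\delta^2u_1},\frac{v_2}{\delta^3u_1}\Big),
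\]
up to a negligible function supported in a fixed compact subset of $\operatorname{PGL}_2^+(\R)$.
\end{lemma}
\begin{proof}
The phase is $t\Re\log(\gamma z/z)$. By Lemma~\ref{lm:ibp} with $N_1=N_2=\delta^{-3}$, the integral and its derivatives in $\gamma$ are negligible unless
\[
z\gamma'(z)/\gamma z=1+O^*(\delta^2)
\]
at some point $z$ of the support. Write $\gamma=p_{\gamma z}k_\theta p_z^{-1}$ projectively, where $p_{x+iy}=n(x)a(y)$. The left-hand side is then $e^{2i\theta}+O^*(\delta^3)$, so we may take $\theta\pl\delta^2$. Multiplying out and normalising $u_1=1$, we get $v_1\pl\delta$, $u_2\pl\delta^2$ and $v_2\pl\delta^3$. We may thus insert a tame cutoff to this box.

Give weight $1$ to $v_1$ and $\log|z|$, weight $2$ to $u_2$, and weight $3$ to $v_2$ and $\Re z$. The Taylor series of
\[
\Re\gamma z=\frac{ac|z|^2+(ad+bc)\Re z+bd}{|cz+d|^2}
\]
has only terms of weight at least $3$. That of
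\[
2\log\Big|\frac{d\cdot\gamma z}{az}\Big|=\log\Big(1+\frac{2b\Re z}{a|z|^2}+\frac{b^2}{a^2|z|^2}\Big)-\log\Big(1+\frac{2c\Re z}{d}+\frac{c^2|z|^2}{d^2}\Big)
\]
has only terms of weight at least $5$, because the two terms $u_2^2$ cancel. Since $t\asymp\delta^{-5}$, the integrand is $|a/d|^{it}$ times a tame function of the five rescaled variables. Integration over $z$ gives the claim.
\end{proof}

Let $\Xi$ be the spherical function on $\Hb$ with eigenvalue $\frac14+T^2$ and $\Xi(i)=1$.

\begin{lemma}\label{lm:lower}
There is a wave packet $F$ of frequency $T$ with $|\int_\Hb F\,\Xi|\gg\delta^6$.
\end{lemma}
\begin{proof}
Take a fixed non-zero $W\geq0$ supported in $[1,2]\times[-c,c]$, with $c$ small. On the support of $F$, the distance from $z$ to $i$ is $\rho=\log|z|+O(c^2\delta^5)$. We use the classical asymptotic formula
\[
\Xi(z)=\Big(\frac{2}{\pi T\sinh\rho}\Big)^{1/2}\Big(\cos\big(T\rho-\tfrac\pi4\big)+O\big((T\rho)^{-1}\big)\Big),
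\]
whose first factor is $\asymp\delta^2$. Moreover,
\[
2|z|^{iT}\cos(T\rho-\tfrac\pi4)=e^{i\pi/4}+e^{-i\pi/4}|z|^{2iT}+O(c^2).
\]
The middle term contributes negligibly, and the support has area $\asymp\delta^4$.
\end{proof}

\section{Global framework}\label{sec:global}

\subsection{Automorphic forms}

Let $D$ be the reduced discriminant of $B$, and let $\Oc_n$ be the set of elements of norm $n$ in $\Oc$. We normalise the Hecke operator attached to $\Gamma\backslash\Oc_n$ by the factor $n^{-1/2}$. By multiplicity one we may assume that $\varphi$ is real, that $\Vert\varphi\Vert_2=1$, and that $\varphi$ has real Hecke eigenvalues $\lambda_\pi(n)$ for all $n\geq1$. Here $\pi\subset L^2(\Gamma\backslash G)$ is the representation generated by $\varphi$. We use the following known results.

\begin{itemize}
\item There is a Maa\ss{} newform on $\Gamma_0(D)$ with the same Laplace and Hecke eigenvalues \cite{JL}. Let $\pi'\subset L^2(\Gamma_0(D)\backslash G)$ be the representation it generates. A smooth vector $\psi\in\pi'$ has an expansion
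\[
\psi(n(x)a(y))=\sum_{n\neq0}\frac{\lambda_\pi(|n|)}{\sqrt{|n|}}\,\omega_\psi(ny)e(nx),
\]
and every function in $C_c^\infty(\R^\times)$ occurs as some $\omega_\psi$ \cite{JS}.
\item By Rankin--Selberg theory, $\sum_{n\leq x}\lambda_\pi(n)^2\sim c_\pi x$. By \cite{HL} and \cite{Iw1,Iw2} we have
\begin{equation}\label{eq:RS}
c_\pi\gg T^{-\eps},\qquad\sum_{n\leq x}\lambda_\pi(n)^2\ll T^\eps x\quad\text{for all }x>0 .
\end{equation}
If $\sigma\neq\pi$ occurs in the discrete or continuous spectrum of $\Gamma\backslash G$, then $\sum_n\lambda_\pi(n)\lambda_\sigma(n)n^{-s}$ is holomorphic for $\Re s\geq\frac34$. It has polynomial growth there, in $s$ and in the spectral parameter of $\sigma$.
\item The closed horocycles $\{n(x)a(y)\colon 0\leq x\leq1\}$ equidistribute in $\Gamma_0(D)\backslash G$ as $y\to0$ \cite{Sa}. We equip this space with the probability measure. In particular,
\begin{equation}\label{eq:psinorm}
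\Vert\psi\Vert_2^2=c_\pi\int_{\R^\times}|\omega_\psi(y)|^2\,\frac{dy}{|y|}.
\end{equation}
\end{itemize}

For $g'\in G$ put $\hgt(g')=\max_{\gamma\in\SL_2(\Z)}\Im(\gamma g'i)$. No vector in $\pi'$ can concentrate in the cusps, in the following sense.

\begin{lemma}\label{lm:cusp}
Every smooth $\psi\in\pi'$ satisfies $\int|\psi|^2\hgt^{1/2}\pl\Vert\psi\Vert_2^2$.
\end{lemma}
\begin{proof}
By Parseval, the mass of $|\psi|^2$ above height $H\geq1$ in the cusp $\infty$ is
\[
\ll\int_K\int_{\R^\times}|\omega_{\pi'(k)\psi}(y)|^2\sum_{n\leq|y|/H}\lambda_\pi(n)^2\,\frac{dy}{y^2}\,dk\pl\frac{\Vert\psi\Vert_2^2}{H}.
\]
Here we used \eqref{eq:RS} and \eqref{eq:psinorm}. The Atkin--Lehner operators act on $\pi'$ by signs, and they permute the cusps transitively since $D$ is squarefree. So the same bound holds at every cusp. Now sum over dyadic $H$.
\end{proof}

From now on we fix a non-zero real function $\omega\in C_c^\infty(\R_{>0})$, and we let $\psi$ be the vector with $\omega_\psi=\omega$. Thus $\Vert\psi\Vert_2\pl1$. The Lie algebra acts on $\omega_\psi$ by differential operators that are polynomial in $T$. Sobolev's inequality and cuspidality therefore give
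\begin{equation}\label{eq:decay}
\psi(g')\ll T^{O(1)}\hgt(g')^{-2}.
\end{equation}

\subsection{Theta functions}

Let $(V,Q)$ be a non-degenerate real quadratic space of dimension $l$. We use the bilinear form with $(x,x)=2Q(x)$ and the self-dual measure. The Weil representation on Schwartz functions is determined by
\[
\mathrm r(n(b))\Phi(x)=e(bQ(x))\Phi(x),\qquad\mathrm r(a(y))\Phi(x)=y^{l/4}\Phi(\sqrt y\,x),
\]
and by letting $\mathrm r(w)$ be a unimodular multiple of the Fourier transform with kernel $e((x,x'))$. For odd $l$ the operator $\mathrm r(g')$ is defined only up to sign, which will not matter. The Wigner function
\[
\Wc_\Phi(x,\xi)=\int_V\Phi(x+\tfrac h2)\overline{\Phi(x-\tfrac h2)}\,e((h,\xi))\,dh
\]
satisfies $\Wc_{\mathrm r(g')\Phi}(x,\xi)=\Wc_\Phi((x,\xi)g')$, as one checks on the generators.

Let $L\subset V$ be a lattice whose dual satisfies $L^*\subset2L$, and define $\vartheta_\Phi\geq0$ by
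\[
\vartheta_\Phi(g')^2=\sum_{\mu\in L/L^*}\Big|\sum_{x\in\mu}\mathrm r(g')\Phi(x)\Big|^2 .
\]

\begin{lemma}\label{lm:wigner}
We have
\[
\vartheta_\Phi(g')^2=\vol(V/L)\sum_{x,\xi\in L}\Wc_\Phi((x,\xi)g').
\]
In particular, $\vartheta_\Phi$ is left $\SL_2(\Z)$-invariant, and $\vartheta_\Phi\ll\mathcal S(\Phi)\hgt^{l/4}$ for a fixed Schwartz seminorm $\mathcal S$.
\end{lemma}
\begin{proof}
For the identity we may take $g'=1$. Poisson summation in $\xi$ turns the right-hand side into the sum of $\Phi(x+\frac h2)\overline{\Phi(x-\frac h2)}$ over $x\in L$ and $h\in L^*$. The two arguments run over all pairs in $L$ that are congruent modulo $L^*$. For the bound, take $g'$ in a Siegel set and estimate trivially.
\end{proof}

\section{The global period I}\label{sec:periodI}

Let $F$ be as in Lemma~\ref{lm:lower}. Our microlocalised vector is
\[
\varphi_F(g)=\int_\Hb F(z)\varphi(gz)\,dz .
\]
Let $g$ lie in a fixed compact subset of $G$. Put $\mathcal I=[0,\frac1{10}]$, and let $\chi\colon\mathcal I\to\C$ be measurable with $|\chi|\leq1$. We study the period
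\[
\Pc=\int_{\mathcal I}\chi(\theta)\,\varphi_F(gk_\theta)^2\,d\theta .
\]
For a function $\Phi$ of a matrix, we write $\Phi^\chi(\gamma)=\int_{\mathcal I}\chi(\theta)\Phi(k_\theta^{-1}\gamma k_\theta)\,d\theta$. All lattices in this section are conjugates by $g$ of fixed lattices, so the estimates are uniform in $g$.

\subsection{The square as a theta lift}

For $\det\gamma>0$ put
\[
\kappa(\gamma)=\int_\Hb F(\gamma z)F(z)\,dz,\qquad\Phi(\gamma)=\kappa(\gamma)\,\omega(\det\gamma).
\]
Note that there is no complex conjugate. On the quadratic space $(\Mat_2(\R),\det)$ we form the theta series
\[
\Theta(g')=\sum_{\gamma\in g^{-1}\Oc g}\mathrm r(g')\Phi^\chi(\gamma).
\]
It is left $\Gamma_0(D)$-invariant, because the norm form of $\Oc$ has level $D$ and square discriminant. It satisfies $\Theta\ll T^{O(1)}\hgt$.

\begin{lemma}\label{lm:shimizu}
We have $\langle\Theta,\psi\rangle=Cc_\pi\Pc$, where $C>0$ depends only on $\Gamma$ and $\omega$.
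\end{lemma}
\begin{proof}
Regard $F$ as a right $K$-invariant function on $G$. Then $\pi(\kappa)=\pi(F)\pi(\overline F)^*$. As $\varphi$ is real and spans the $K$-fixed line, this is the rank one operator $\langle\,\cdot\,,\overline{\varphi_F}\rangle\varphi_F$. Its kernel is $\varphi_F(g_1)\varphi_F(g_2)$. Hence, if $\mathcal E_\sigma$ denotes the value at $(g,g)$ of the kernel of $\sigma(\kappa^\chi)$, then $\mathcal E_\pi=\Pc$.

The Fourier expansions and the pretrace formula give
\begin{align*}
\int_0^1(\Theta\overline\psi)(n(x)a(y))\,dx
&=y\sum_{n\geq1}\omega(ny)^2\frac{\lambda_\pi(n)}{\sqrt n}\sum_{\gamma\in\Oc_n}\kappa^\chi(g^{-1}\gamma g)\\
&=\int\mathcal E_\sigma\cdot y\sum_{n\geq1}\omega(ny)^2\lambda_\pi(n)\lambda_\sigma(n)\,d\sigma ,
\end{align*}
where $d\sigma$ is the spectral measure. Let $y\to0$, keeping $T$ fixed. The left-hand side tends to $\langle\Theta,\psi\rangle$. On the right, $\mathcal E_\sigma$ decays rapidly in $\sigma$. A contour shift to $\Re s=\frac34$ shows that the terms $\sigma\neq\pi$ contribute $O_T(y^{1/4})$. The term $\sigma=\pi$ gives the claim.
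\end{proof}

\subsection{Splitting off the trace}

From now on $V$ is the space of matrices of trace zero, with $Q=\det$. We write $\gamma=\tau+x$ with $\tau=u_1\in\R$ and $x\in V$. An element $x$ of the cone $V^+=\{\det x>0,\ u_2>0\}$ fixes a point $z_x\in\Hb$, with $|z_x|^2=-b/c$ and $\Re z_x=v_1/c$. By a \emph{ternary packet} we mean a function
\[
\Psi(x)=|z_x|^{2iT}\,W\Big(\frac{\log|z_x|}\delta,\frac{\Re z_x}{\delta^3},\det x\Big)
\]
supported in the part of $V^+$ where $\det x\asymp1$.

For a fixed, sufficiently divisible integer $N$, put $L_1=N^{-1}\Z$ and $L=N^{-1}(g^{-1}\Oc g\cap V)$. Both lattices satisfy the hypothesis of Lemma~\ref{lm:wigner}, and
\begin{equation}\label{eq:sandwich}
L_1^*\oplus L^*\subset g^{-1}\Oc g\subset L_1\oplus L .
\end{equation}
For a large absolute constant $A_0$, define
\[
\mathcal N(\Psi)=\int_{\SL_2(\Z)\backslash G,\ \hgt\leq T^{A_0}}\vartheta_{\Psi^\chi}(g')^2\,dg' .
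\]

\begin{lemma}\label{lm:split}
There is a ternary packet $\Psi$ with $\Pc\pl\delta^5\mathcal N(\Psi)^{1/2}+T^{-10}$.
\end{lemma}
\begin{proof}
The function $F_2(z)=\overline{F(-1/z)}$ is a wave packet of frequency $T$, and $\kappa(\gamma)=\int F(\gamma w^{-1}z)\overline{F_2(z)}\,dz$. By Lemma~\ref{lm:coeff} we have, up to a negligible function,
\[
\kappa(\gamma)=\delta^4\Big|\frac bc\Big|^{iT}W\Big(\frac{v_2}{\delta u_2},\frac{\tau}{\delta^2u_2},\frac{v_1}{\delta^3u_2}\Big).
\]
The key point is that the oscillating factor $|b/c|^{iT}=|z_x|^{2iT}$ does not depend on $\tau$.

The parts $u_2>0$ and $u_2<0$ contribute equally to $\Theta$. By Fourier inversion in $\tau/\delta^2$, the part of $\Phi$ with $u_2>0$ equals, up to a negligible function,
\[
\delta^4\int_{\nu\pl1}W_\nu(\tau/\delta^2)\,\Psi_\nu(x)\,d\nu .
\]
Here the $W_\nu$ are tame and the $\Psi_\nu$ are ternary packets. Conjugation by $K$ fixes $\tau$, and $W_\nu(\tau/\delta^2)=\delta\cdot\mathrm r(a(\delta^{-4}))W_\nu(\tau)$.

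The Weil representation of $\R\oplus V$ is the tensor product of those of the summands. By \eqref{eq:sandwich} and Lemma~\ref{lm:wigner}, the theta series belonging to a given $\nu$ is therefore
\[
\pl\delta^5\hgt(g'a(\delta^{-4}))^{1/4}\,\vartheta_{\Psi_\nu^\chi}(g').
\]
By \eqref{eq:decay}, the negligible functions and the region $\hgt>T^{A_0}$ contribute $O(T^{-11})$ to $\langle\Theta,\psi\rangle$. To the rest we apply Cauchy--Schwarz. Lemma~\ref{lm:cusp}, used for the translate $\pi'(a(\delta^4))\psi$, gives
\[
\int|\psi(g')|^2\hgt(g'a(\delta^{-4}))^{1/2}\,dg'\pl1 .
\]
We conclude by Lemma~\ref{lm:shimizu} and \eqref{eq:RS}.
\end{proof}

\subsection{The norm of the ternary factor}

The form $\varphi$ has now left the problem. On $V^+$, Lebesgue measure is a multiple of $Q^{1/2}\,dQ\,dz$. Lemma~\ref{lm:coeff} therefore shows that, up to a negligible function,
\begin{equation}\label{eq:m}
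\int_V\Psi(\gamma x\gamma^{-1})\overline{\Psi(x)}\,dx=\delta^4m(\gamma),\qquad
m(\gamma)=\Big|\frac ad\Big|^{2iT}W\Big(\frac{v_1}{\delta u_1},\frac{u_2}{\delta^2u_1},\frac{v_2}{\delta^3u_1}\Big).
\end{equation}
The bracket identifies $\bigwedge^2V$ with $V$. Let $L'=[L,L]$, and let $\Lambda=\Z\oplus(L')^*\subset\Mat_2(\R)$. Fix $\omega_0\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$.

\begin{lemma}\label{lm:norm}
Up to a negligible error,
\[
\mathcal N(\Psi)\ll\delta^4\int_{\mathcal I}\int_{\mathcal I}\Big|\sum_{\gamma\in\Lambda,\ u_1>0}\omega_0\Big(\frac{u_1}{T^2}\Big)\frac{m(k_\theta^{-1}\gamma k_{\theta'})}{\det\gamma}\Big|\,d\theta\,d\theta' .
\]
\end{lemma}
\begin{proof}
We first locate $\Wc=\Wc_{\Psi^\chi}$. On its support we have $u_2(x)\asymp1$ and $v(x)\pl\delta$. The phase of $\Psi$ is $2T\artanh(v_2/u_2)$. After conjugation by $k_\theta$ with $\theta\in\mathcal I$, its $v_2$-derivative is still positive and $\asymp T$. In the integral defining $\Wc$, the $h$-gradients of the two phases add. By Lemma~\ref{lm:ibp} with all $N_i=\delta^{-3}$, the function $\Wc$ is negligible unless $|\xi|\asymp|v_2(\xi)|\asymp T$. Inserting a cutoff in $\xi/T$, we see that $\Wc$ differs by a negligible function from a smooth function $\Wc_0$ supported in
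\[
|x|\asymp1,\qquad|\xi|\asymp T,\qquad|[x,\xi]|\asymp T .
\]

The sum of $\Wc_0((x,\xi)g')$ over $L^2$ vanishes unless $\hgt(g')\ll T^2$. In Lemma~\ref{lm:wigner} we may thus replace $\Wc$ by $\Wc_0$, integrate over all of $\SL_2(\Z)\backslash G$, and unfold. The $G$-orbits of independent pairs are the fibres of the bracket, so we can define
\[
\mathcal J([x,\xi])=\int_G\Wc_0((x,\xi)g')\,dg' .
\]
This is a smooth function supported in $|\eta|\asymp T$, with $\partial^j\mathcal J\ll_jT^{O(1+|j|)}$. The $\SL_2(\Z)$-orbits of independent pairs in $L^2$ are the oriented sublattices of rank two. If $\eta\in L'$ has content $n$, then $\sum_{c\mid n}c$ of them have bracket $\eta$. Up to a constant factor and a negligible error, $\mathcal N(\Psi)$ therefore equals
\begin{equation}\label{eq:unfold}
\sum_{c\geq1}c\,\omega_0\Big(\frac c{T^2}\Big)\sum_{\eta\in L'}\mathcal J(c\eta)=\frac1{\vol(V/L')}\sum_{c\geq1}\omega_0\Big(\frac c{T^2}\Big)\sum_{\zeta\in(L')^*}\frac{\widehat{\mathcal J}(\zeta/c)}{c^2}.
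\end{equation}
The factor $\omega_0$ could be inserted because only $c\ll T$ occur on the left. We may truncate the last sum at $|\zeta|\leq T^{O(1)}$.

The group $\SL(V)\times G$ acts transitively on independent pairs, and it preserves both $dx\,d\xi$ and $d\eta\,dg'$. These measures are hence proportional. Replacing $\Wc_0$ by $\Wc$ again, we find that $\widehat{\mathcal J}(\zeta)$ is, up to a negligible error, a constant multiple of
\[
\iint\Wc(x,\xi)\,e\big(-([\zeta,x],\xi)\big)\,dx\,d\xi=\int_V\Psi^\chi(x_+)\overline{\Psi^\chi(x_-)}\,dx,\qquad x_\pm=x\pm\tfrac12[\zeta,x].
\]
Put $\gamma=1+\zeta$. Since $\zeta^2$ is a scalar, we have $x_+\gamma=\gamma x_-$. For $x_\pm\in V^+$ this forces $\det\gamma>0$. The map $x\mapsto x_-$ has determinant $\det\gamma$. By \eqref{eq:m}, the last integral thus equals
\[
\frac{\delta^4}{\det\gamma}\int_{\mathcal I}\int_{\mathcal I}\chi(\theta)\overline{\chi(\theta')}\,m(k_\theta^{-1}\gamma k_{\theta'})\,d\theta\,d\theta'
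\]
up to a negligible error. We insert this in \eqref{eq:unfold} and use $c^2\det(1+\zeta/c)=\det(c+\zeta)$. The support of $m$ forces $|\zeta|\ll c$, so the truncation can be removed.
\end{proof}

\section{The lattice sum}\label{sec:lattice}

This section is independent of automorphic forms. We use the Euclidean inner product on $\C^2$, and we let $k=(\alpha,\beta)\in\Tb^2=(\R/2\pi\Z)^2$ act by $k(u,v)=(e^{i\alpha}u,e^{i\beta}v)$. The lattice $\Lambda\subset\C^2$ ranges over a fixed compact set of lattices. Thus a unit cube contains $O(1)$ lattice points, and non-zero lattice vectors have length $\gg1$. The same holds for the Euclidean dual $\Lambda^\vee$.

\begin{defn}
A \emph{box function} of size $U$ is a function
\[
\Phi(\gamma)=\Big|\frac{u_1+v_1}{u_1-v_1}\Big|^{it}W\Big(\frac{u_1}U,\frac{v_1}{\delta U},\frac{u_2}{\delta^2U},\frac{v_2}{\delta^3U}\Big),\qquad|t|\asymp T,
\]
supported where $u_1\asymp U$.
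\end{defn}

\begin{prop}\label{pr:lattice}
Let $\Phi$ be a box function of size $1\ll U\ll T^2$, and put $S(k)=\sum_{\gamma\in\Lambda}\Phi(k\gamma)$. Then
\[
\int_{\Tb^2}|S(k)|\,dk\pl\delta^2U^2 .
\]
If $U\geq T^{3/2}$, then $S(k)$ is negligible for every $k$.
\end{prop}

\subsection{Reductions}

\begin{lemma}\label{lm:fourier}
Up to a negligible function, $\widehat\Phi(u,v)=U^4T^{-2}\,\Phi^*(\pm(v,u))$, where $\Phi^*$ is a box function of size $T/U$.
\end{lemma}
\begin{proof}
We mark dual variables by a star. The integrals over $u_2$ and $v_2$ give $\delta^5U^2$ times a tame function of $\delta^2Uu_2^*$ and $\delta^3Uv_2^*$. In the variables $a$ and $d$ of \eqref{eq:coords}, the remaining phase is $t\log(a/d)-\pi(aa^*+dd^*)$. It is stationary at $a_0=t/(\pi a^*)$ and $d_0=-t/(\pi d^*)$.

Substitute $a=a_0(1+y_1T^{-1/2})$ and $d=d_0(1+y_2T^{-1/2})$. Integration by parts restricts us to $y_1,y_2\pl1$. The phase becomes $t\log|d^*/a^*|$ plus a function of $(y_1,y_2)$ alone, and the Jacobian is $\asymp U^2/T$. Finally, $a_0-d_0=2tu_1^*/(\pi a^*d^*)$ and $T^{-1/2}\leq\delta$. Hence the amplitude is tame in $Uv_1^*/T$ and $Uu_1^*/(\delta T)$, and it is supported where $\pm v_1^*\asymp T/U$.
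\end{proof}

By Poisson summation, this proves the last assertion of the proposition. It also reduces the first one to $U\leq T^{1/2}$.

Next, only $\gamma$ with $|u|\asymp U$ and $|v|\pl\delta U$ contribute. For these we have $\int|\Phi(k\gamma)|\,dk\pl\delta^2\min(1,\delta^3U/|v|)$. Summing over unit cubes gives $\int|S|\pl\delta^2U^2(1+\delta^4U^2)$. We may therefore assume that
\[
P=\delta^2U\quad\text{satisfies}\quad1\leq P\leq\delta^{-1/2}.
\]

\subsection{Differencing}

Put $X_0=\delta^{-2/3}P^{1/6}$ and $Y_0=\delta^{-1/3}P^{-1/6}$. We will use the relations
\begin{equation}\label{eq:params}
\begin{gathered}
X_0Y_0=\delta^{-1},\qquad Y_0\leq\delta^{-1/3},\qquad P\leq X_0\leq\delta^{-3/4},\\
\delta Y_0^2(P+Y_0)\leq2,\qquad\delta^2X_0^2P\leq1,\qquad\delta^2X_0^3\leq P .
\end{gathered}
\end{equation}
Split $\Phi$ smoothly into pieces $\Phi_b$, where $b$ runs through dyadic values with $X_0^{-1}\leq b\pl1$. On the support of $\Phi_b$ we have $|v_1|\ll b\delta U$, and even $|v_1|\asymp b\delta U$ unless $b=X_0^{-1}$. Let $S_b$ be the corresponding sum. With a fixed bump function $\omega_1$ on $\R^2$ of integral one,
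\[
S_b(k)=\int_{\R^2}\sum_{\gamma\in\Lambda}\Phi_b(k\gamma)\,\omega_1\Big(\frac{u_1(k\gamma)}{PX_0}-m_1,\frac{v_1(k\gamma)}{PY_0}-m_2\Big)\,dm .
\]
Only a set of $m$ of measure $\ll b\delta^{-2}$ contributes.

We apply Cauchy--Schwarz in $m$ and open the square as a sum over pairs $\gamma+Ph,\gamma$. Then we apply Poisson summation in $\gamma$, with dual variable $\xi/(\delta P)$. Thus
\[
h=(h_u,h_v)\in P^{-1}\Lambda,\qquad\xi=(\xi_u,\xi_v)\in\delta P\Lambda^\vee .
\]
We always count $h$ by cubes of side $1/P$, and $\xi$ by cubes of side $\delta P$. Write
\[
kh=(p+iq,\ r+is),\qquad k\xi=(p'+iq',\ r'+is').
\]
In each Fourier integral we pass to the midpoint of the pair, integrate out $u_2$ and $v_2$, and put $(u_1,v_1)=U(x,y)$. This produces a factor $\delta^5U^4$. Up to a negligible error we obtain
\begin{equation}\label{eq:Sigma}
\int_{\Tb^2}|S_b|^2\ll\delta^4U^4\cdot\Sigma,\qquad\Sigma=\frac b\delta\sum_{h,\xi}|I(h,\xi)|,
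\end{equation}
where
\[
I(h,\xi)=\int_{\Tb^2}J\,dk,\qquad J=\iint A\cdot e(\delta^{-3}\mathcal G)\,dx\,dy .
\]
The amplitude $A$ is a tame function of
\begin{equation}\label{eq:amp}
x,\quad\frac y{b\delta},\quad\frac p{X_0},\quad\frac r{Y_0},\quad q,\quad\frac s\delta,\quad\frac{q'}\delta,\quad s' .
\end{equation}
It is supported where $x\asymp1$ and $|y|\ll b\delta$, and where $|y|\asymp b\delta$ if $bX_0$ is large. With $c=t/(\pi T)$ and $f(x,y)=c\artanh(y/x)$, the phase is
\begin{align}
\mathcal G&=\delta^{-2}\big(f(x+\tfrac12\delta^2p,y+\tfrac12\delta^2r)-f(x-\tfrac12\delta^2p,y-\tfrac12\delta^2r)\big)-p'x-r'y\notag\\
&=pf_x+rf_y-p'x-r'y+\mathcal G_1 .\label{eq:phase}
\end{align}
The remainder $\mathcal G_1$ is $\delta^4$ times a fixed average of $(p\partial_x+r\partial_y)^3f$. For reference, up to factors $1+O(y^2)$ we have
\begin{equation}\label{eq:f}
\begin{gathered}
f_x=-\frac{cy}{x^2},\qquad f_y=\frac cx,\qquad f_{xy}=-\frac c{x^2},\qquad f_{xx}=f_{yy}=\frac{2cy}{x^3},\\
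f_{xxy}=f_{yyy}=\frac{2c}{x^3},\qquad f_{xxx}=f_{xyy}=-\frac{6cy}{x^4}.
\end{gathered}
\end{equation}
By \eqref{eq:Sigma}, it remains to show that $\Sigma\pl1$.

\subsection{The inner integral}

\begin{lemma}\label{lm:inner}
Fix $k$ and $h\neq0$.
\begin{enumerate}
\item The integral $J$ is negligible unless, at some point in the support of $A$,
\begin{equation}\label{eq:grad}
p'=pf_{xx}+rf_{xy}+O^*(\delta),\qquad r'=pf_{xy}+rf_{yy}+O^*(\delta).
\end{equation}
This confines $k\xi$ to a set covered by $O^*(N(h))$ cubes of side $\delta P$, where
\[
N(h)=\frac{|h|}{\delta^2P^2}\Big(1+\frac{b|h|}P\Big).
\]
\item We have $J\pl\delta^3E$, where $E=\prod_\pm(|p\pm r|+\delta^3)^{-1/2}$. If $|r|\geq1$, then $E$ may be replaced by $E'=\min(E,\delta^{-1/2})$.
\item If $s\pl\delta$, then $\int_0^{2\pi}E\,d\alpha\pl|h|^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply Lemma~\ref{lm:ibp} with $N_1=N_2=\delta^{-2}$, noting that $b\geq\delta$ and $\delta^4|h|^3\leq\delta$. By \eqref{eq:grad} and \eqref{eq:f}, the point $(p',r')$ lies within $O^*(\delta+b\delta|h|)$ of a segment of length $O(|h|)$. We also have $q'\pl\delta$, $s'\pl1$ and $|h|\gg1/P\geq\delta P$. This gives the count.

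For (2), note that $\mathcal G$ is the sum of a function of $x+y$ and a function of $x-y$. Their second derivatives have size $\asymp|p\pm r|$. Expand $A$ as a Fourier integral in $(x,y)$, whose $L^1$-norm is $\pl1$, and apply van der Corput's second derivative bound in both variables. Now suppose that $|r|\geq1$ and $E>\delta^{-1/2}$. Then $||p|-|r||\leq\delta$, so $|\mathcal G_{xx}|\gg1$. Using the second derivative bound in $x$ and the trivial bound in $y$, we get $J\pl\delta^{5/2}$.

For (3), shift $\alpha$ so that $p=|h_u|\cos\alpha$, and note that $\max(|h_u|,|r|)\asymp|h|$. The claim is clear if $|r|\geq2|h_u|$. Otherwise it follows because $\int|\cos^2\alpha-\rho^2|^{-1/2}\,d\alpha$ has only logarithmic singularities in $\rho$. The terms $\delta^3$ cut these off at $O(\log T)$.
\end{proof}

Put $X=|h_u|\pl X_0$ and $Y=|h_v|+\delta\pl Y_0$. Let $Z=T^{C\eps}$. We take the constant $C$ so large that $Z^{1/4}$ exceeds the factors $T^{O(\eps)}$ in the support conditions \eqref{eq:amp} and in the estimates for critical points below. None of these factors depends on $Z$. We call $h$ \emph{generic} if
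\[
X>ZY\quad\text{and}\quad bX>Z .
\]
For the other shifts we use no cancellation in $k$.

\subsection{Non-generic shifts}

\subsubsection*{The shift $h=0$}

The phase is linear, so $J$ is negligible unless $p'\pl\delta^3$ and $r'\pl\delta^2/b$. Hence $\xi_u\pl\delta$ and $\xi_v\pl1$. Since $J\pl b\delta$, we have $b\delta^{-1}I\pl\min(1,\delta^2/|\xi_v|)$. The sum over $\xi$ is $\pl1+P^{-2}$.

\subsubsection*{Shifts $h\neq0$ with $Y\leq Z$}

Here $b|h|\pl1$. The condition $s\pl\delta$ restricts $\beta$ to a set of measure $\pl\delta/Y$. The integral of $E$ over those $\alpha$ with $q\pl1$ is $\pl|h|^{-1}(1+X)^{-1}$. For $X\leq Z^2$ this is Lemma~\ref{lm:inner}(3). For $X>Z^2$ we have $E\asymp1/X$, and $\alpha$ lies in a set of measure $\pl1/X$. By Lemma~\ref{lm:inner}, the contribution of $h$ to $\Sigma$ is
\[
\pl\frac b\delta\cdot N(h)\cdot\frac\delta Y\cdot\frac{\delta^3}{|h|(1+X)}\pl\frac{b}{P^2(1+X)}\cdot\frac\delta Y .
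\]
The first factor sums to $O^*(1)$ over the squares of side $1/P$ covering $|h_u|\pl1/b$. The second sums to $O^*(1+\delta P^2)=O^*(1)$ over those covering $|h_v|\leq Z$.

\subsubsection*{Shifts with $Y>Z$}

Here $X\pl X_1=\max(Y,1/b)$. By \eqref{eq:grad}, only $\xi$ with $|\xi_u|\asymp Y$ contribute. For each of them, $q'\pl\delta$ restricts $\alpha$ to a set of measure $\pl\delta/Y$.

Fix $\beta$ with $s\pl\delta$. Cut the set of $\alpha$ with $q\pl1$ into arcs of length at most $\ell=\delta P/Y$. There are $\pl1+\ell^{-1}(1+X)^{-1}$ arcs. Along one of them, both $p$ and $k\xi$ move by $O^*(\delta P)$. So only $O^*(N(h))$ vectors $\xi$ contribute to each arc. Moreover,
\[
\sum_{\text{arcs}}\sup E'\pl\frac1{1+|X-Y|}\Big(1+\frac{Y}{\delta P(1+X)}\Big).
\]
Indeed, if $|X-Y|>Z$, then $E\ll|X-Y|^{-1}$. Otherwise we use that $E'$ has $O(1)$ intervals of monotonicity in $\alpha$. The sum is then $\ll\ell^{-1}\int E\,d\alpha+\delta^{-1/2}\pl(\delta P)^{-1}$.

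Since $\beta$ lies in a set of measure $\pl\delta/Y$, the contribution of $h$ is
\[
\pl\frac b\delta\cdot N(h)\cdot\frac{\delta^2}{Y^2}\cdot\frac{\delta^3}{1+|X-Y|}\Big(1+\frac Y{\delta P(1+X)}\Big).
\]
We sum this over $X\pl X_1$ and a dyadic range of $Y$, by comparison with $P^4\int dh$. The result is
\[
\pl b\Big(1+\frac{bX_1}P\Big)\big(\delta^2P^2X_1^2+\delta PX_1Y\big).
\]
For $X_1=Y$ this is $\pl\delta Y_0^2(P+Y_0)$. For $X_1=1/b$ it is $\pl\delta^2P^2X_0+\delta PY_0$. Both are $O(1)$ by \eqref{eq:params}.

\subsection{Generic shifts}

We now use stationary phase in all four variables. Put
\[
M=Y+b\delta X,\qquad\eta=(\delta^3/M)^{1/2},\qquad e_0=(bX)^{-1}<Z^{-1}.
\]
Then $\eta\leq\delta\leq e_0$, $M\eta\leq\delta$ and $M/X=o(1)$. On the support of $A$ we have $|y|\asymp b\delta$ and $|p|\asymp X$. By \eqref{eq:grad} we may assume that $|\xi_v|\asymp X$ and $|\xi_u|\ll M$.

\subsubsection*{The volume of the critical set}

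Substitute $y=M\tilde y/X$, and regard $\phi=\mathcal G/M$ as a function of $(x,\tilde y,\alpha,\beta)$. By \eqref{eq:phase} and \eqref{eq:f}, all its derivatives are $O(1)$. The part coming from $\mathcal G_1$ has derivatives $O(\delta^4X^2)=O(\delta^2)$.

By \eqref{eq:amp}, each derivative of $A$ costs $\pl X+M/\delta\pl\eta^{-1}$. Also, $\delta^{-3}\mathcal G=\eta^{-2}\phi$. Lemma~\ref{lm:ibp} therefore gives
\begin{equation}\label{eq:vol}
I(h,\xi)\pl\frac MX\vol(\mathcal C),\qquad\mathcal C=\{\nabla\phi\pl\eta\}\cap\operatorname{supp}A .
\end{equation}

The support of $A$ is covered by $O(1)$ products of intervals on which all the size conditions above hold. We treat these separately. Since $q,s'\pl1$, the intervals for $\alpha$ and $\beta$ have length $\pl1/X$. From $\partial_\alpha(p,p')=-(q,q')$ and $\partial_\beta(r,r')=-(s,s')$ we find
\[
|\phi_{x\tilde y}|\asymp1,\qquad\phi_{xx}\ll1,\qquad\phi_{\tilde y\tilde y}=o(1),\qquad
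\phi_{x\alpha},\ \phi_{x\beta},\ \phi_{\tilde y\alpha},\ \phi_{\tilde y\beta},\ \phi_{\alpha\beta}\pl e_0 .
\]
Let $D_1$ and $D_2$ be the values of $\phi_{\alpha\alpha}$ and $\phi_{\beta\beta}$ at one chosen point of $\mathcal C$. By the mean value theorem, the difference of any two points of $\mathcal C$ satisfies
\begin{equation}\label{eq:mvt}
|\Delta x|+|\Delta\tilde y|+|D_1\Delta\alpha|+|D_2\Delta\beta|\pl\eta+e_0(|\Delta\alpha|+|\Delta\beta|).
\end{equation}
To see this, first use $\phi_x$ and $\phi_{\tilde y}$ to bound $\Delta x$ and $\Delta\tilde y$. It follows that $\mathcal C$ has diameter $\pl e_0$. Hence $\phi_{\alpha\alpha}$ and $\phi_{\beta\beta}$ vary by $O^*(e_0)$ on its convex hull. Now use $\phi_\alpha$ and $\phi_\beta$.

At the chosen point, the conditions $\phi_x,\phi_{\tilde y}\pl\eta$ give
\begin{equation}\label{eq:crit}
p'=\frac{2cpy}{x^3}-\frac{cr}{x^2}+O^*(\delta),\qquad
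r'=-\frac{cp}{x^2}+O^*(X\eta+X\delta^2+b\delta Y).
\end{equation}
Up to $O(\delta)$ we have $\mathcal G_{\alpha\alpha}=p'x-pf_x$ and $\mathcal G_{\beta\beta}=r'y-rf_y$. Therefore
\begin{equation}\label{eq:D}
MD_1=\frac cx\Big(\frac{3py}x-r\Big)+O^*(\delta),\qquad MD_2=-\frac cx\Big(\frac{py}x+r\Big)+O^*(\delta).
\end{equation}
As $|r|+|py|\asymp M\geq Z\delta$, the larger of $|D_1|$ and $|D_2|$ is $\asymp1$. Let $D_0$ be the smaller one.

By \eqref{eq:mvt}, the angle belonging to $D_0$ determines the other three variables up to $O^*(\eta)$. This angle always lies in an interval of length $\pl1/X$. If $D_0\geq Z^{1/2}e_0$, it lies in one of length $\pl\eta/D_0$. Thus \eqref{eq:vol} yields
\begin{equation}\label{eq:Ibound}
\frac b\delta\,I(h,\xi)\pl\frac{b\delta^5}{XM}\cdot
\begin{cases}D_0^{-1}&\text{if }D_0\geq Z^{1/2}e_0,\\(X\eta)^{-1}&\text{in all cases.}\end{cases}
\end{equation}

\subsubsection*{Counting dual vectors}

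Fix $h$. Cut the set of $\alpha$ with $q\pl1$ into arcs of length at most $\delta P/M$. Cut the set of $\beta$ with $s\pl\delta$ into arcs of length at most $1/X$. This gives $O^*(\mathcal R)$ rectangles, where
\[
\mathcal R=\Big(1+\frac M{\delta PX}\Big)\Big(1+\frac{\delta X}Y\Big).
\]
For $j\in\{\frac13,1,3\}$, consider the linear form $\mathcal L_j(\xi)=p'-jrr'/p$. As $k$ moves through a rectangle, $p'$ and $q'$ change by $O(\delta P)$, and $s'$ by $O(1)$. Further, $p$ changes by $O^*(\delta P/M)$, $r$ by $O^*(\delta)$, and $r'$ by $O^*(\delta/Y)$. Hence $\mathcal L_j(\xi)$ changes by $O^*(\delta P)$.

Let $L_0\geq0$, and consider the $\xi$ whose chosen point lies over a given rectangle and satisfies $\mathcal L_j(\xi)\pl L_0$. Evaluating at one fixed $k$ in the rectangle, we see that their number is
\begin{equation}\label{eq:count}
\pl\frac X{\delta^2P^2}\Big(1+\frac{L_0}{\delta P}\Big).
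\end{equation}

By \eqref{eq:crit} we always have $\mathcal L_1\pl b\delta X$. Now let $c_0>0$ be a small constant, and suppose that $D_0\leq\theta$ with $e_0\leq\theta\leq c_0$. By \eqref{eq:D}, the quantity $py/x$ equals $r/3$ or $-r$ up to $O(\theta M)+O^*(\delta)$. It follows that $Y\asymp M\asymp b\delta X\leq1$. Then \eqref{eq:crit} gives
\[
\mathcal L_{1/3}\pl\theta b\delta X\qquad\text{or}\qquad\mathcal L_3\pl\theta b\delta X .
\]
Put $\theta_0=\min(c_0,Z^{1/2}Pe_0)$, so that $\theta_0\geq Z^{1/2}e_0$. From \eqref{eq:count} and a dyadic decomposition in $D_0$ we obtain
\begin{equation}\label{eq:xisum}
\sum_{\xi\colon D_0\geq\theta_0}\frac1{D_0}\pl\frac{\mathcal RX}{\delta^2P^2}\Big(1+\frac{bX}P\Big),\qquad
\sum_{\xi\colon D_0<\theta_0}1\pl\frac{\mathcal RX}{\delta^2P^2}.
\end{equation}

\subsubsection*{Summing over the shifts}

There are $\ll P^2X^2(1+P^2Y^2)$ shifts $h$ with $X$ and $Y$ in given dyadic ranges. Note also that $1+bX/P\pl X_0/P$. By \eqref{eq:Ibound} and \eqref{eq:xisum}, the terms with $D_0\geq\theta_0$ contribute
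\[
\pl\frac{b\delta^3X^2}M\cdot\mathcal R\cdot(1+P^2Y^2)\cdot\frac{X_0}P
\]
to $\Sigma$. If $Y\geq\delta X$, this is
\[
\pl\Big(\frac{\delta^3X^2}Y+\frac{\delta^2X}P\Big)(1+P^2Y^2)\frac{X_0}P\pl\delta^2X_0^2P+\delta^2X_0^2Y_0^2 .
\]
If $\delta\leq Y\leq\delta X$, then $\mathcal R\pl\delta X/Y$ and $b/M\leq1/(\delta X)$. In this case we get
\[
\pl\frac{\delta^3X^2}Y(1+P^2Y^2)\frac{X_0}P\pl\frac{\delta^2X_0^3}P+\delta^4X_0^4P .
\]

Finally, terms with $D_0<\theta_0$ occur only if $Y\asymp M\asymp b\delta X$. Then $\mathcal R\pl1/b$ and $(X\eta)^{-1}\asymp\delta^{-1}(b/X)^{1/2}$. Their contribution is
\[
\pl\delta(X/b)^{1/2}(1+b^2\delta^2P^2X^2)\pl\delta X_0+\delta^3P^2X_0^{5/2}.
\]
All three bounds are $O(1)$, by \eqref{eq:params} and $P^2\leq\delta^{-1}$. We conclude that $\Sigma\pl1$, and Proposition~\ref{pr:lattice} is proved.\qed

\section{The global period II}\label{sec:periodII}

We return to the notation of Section~\ref{sec:periodI}.

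\begin{prop}\label{pr:period}
Uniformly in $\chi$, and for $g$ in a fixed compact set, we have $\Pc\pl\delta^8$.
\end{prop}
\begin{proof}
In Lemma~\ref{lm:norm}, put $\gamma'=k_\theta^{-1}\gamma k_{\theta'}$. Since $\theta,\theta'\in\mathcal I$, we have $u_1(\gamma')\asymp u_1(\gamma)$ with equal signs whenever $m(\gamma')\neq0$. We insert a smooth dyadic partition of unity in $u_1(\gamma')>0$. This writes $m(\gamma')/\det\gamma'$ as a sum of $O(\log T)$ terms $U^{-2}\Phi_U(\gamma')$, where $\Phi_U$ is a box function of size $1\ll U\ll T^2$.

For $U\geq T^{3/2}$ and fixed $\theta,\theta'$, we absorb the factor $\omega_0$ into $\Phi_U$. The sum is then negligible by Proposition~\ref{pr:lattice}. For smaller $U$ this factor equals $1$, and by \eqref{eq:rot} and the same proposition each $U$ contributes $\pl\delta^4\cdot\delta^2$. Thus $\mathcal N(\Psi)\pl\delta^6$, and Lemma~\ref{lm:split} completes the proof.
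\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose $\chi$ so that $\chi(\theta)\varphi_F(gk_\theta)^2=|\varphi_F(gk_\theta)|^2$. Covering $K$ by boundedly many translates of $\{k_\theta\colon\theta\in\mathcal I\}$, we deduce from Proposition~\ref{pr:period} that
\[
\int_K|\varphi_F(gk)|^2\,dk\pl\delta^8 .
\]
On the other hand, the mean value property $\int_K\varphi(gkz)\,dk=\varphi(gi)\,\Xi(z)$ and Lemma~\ref{lm:lower} give
\[
\delta^6|\varphi(gi)|\ll\Big|\int_K\varphi_F(gk)\,dk\Big|\pl\delta^4 .
\]
Hence $\varphi(gi)\ll T^{O(\eps)}\delta^{-2}=T^{2/5+O(\eps)}$. Since $\lambda\asymp T^2$ and $\eps$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
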